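\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title{The operators on noncommutative $L_p$-spaces for $p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $0<p<1$, we describe all bounded linear maps from the $L_p$-space of a II$_1$ factor to a semifinite $L_p$-space: each is the sum of a weighted homomorphism and a weighted antihomomorphism. We deduce that the isomorphism class of $L_p(\M)$ determines a II$_1$ factor $\M$ up to finite index, amplifications and opposites, and that it determines some factors completely.
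\end{abstract}
\maketitle

\section{Introduction}

This paper concerns linear maps between noncommutative $L_p$-spaces below the exponent 1. The background can be found in \cite{PX}. Our main statements involve only semifinite algebras, but Haagerup's spaces enter the proofs through ultraproducts.

In the commutative case, the lack of convexity leaves room for very few operators. Kwapie\'n \cite{Kw} for $p=0$ and Kalton \cite{Ka} for $0<p<1$ proved that every continuous linear map on $L_p[0,1]$ is a sum of weighted composition operators $f\mapsto\sum_n a_n\,(f\circ\sigma_n)$. For von Neumann algebras, formulas of this kind are classical for isometries \cite{Y}, but we know of none for general bounded maps. Much of the progress for $p<1$ has been on inequalities. Pisier and Ricard \cite{PR} obtained the Khintchine inequalities using complex convexity, and Ricard \cite{Ri} refined their method into an anticommutator estimate which settles the regularity of the Mazur maps. As for the isomorphic classification, finite algebras were separated from infinite ones in \cite{HRS} for $1\leq p<2$ and in \cite{SX} for $p<1$. Recently Huang and Sukochev \cite{HS} separated type III from semifinite algebras, and Gao, Huang and Zhu \cite{GHZ} found a continuum of classes among hyperfinite type III algebras when $p\geq1$, $p\neq2$. These results do not distinguish one II$_1$ factor from another.

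We prove the analogue of Kalton's theorem for an arbitrary II$_1$ factor $\M$ and an arbitrary semifinite algebra $\N$ (Theorem \ref{main}). Every bounded map $T:L_p(\M)\to L_p(\N)$ has the form
$$T(x)=a_1\pi(x)h_1b_1+b_2h_2\sigma(x)a_2,$$
with a $*$-homomorphism $\pi$, a $*$-antihomomorphism $\sigma$, and conditions on the weights that are necessary and sufficient. No positivity, injectivity or complete boundedness is assumed.

Knowing all the operators allows us to compose an isomorphism with its inverse. We deduce that if two II$_1$ factors have isomorphic $L_p$-spaces, then one is a \emph{finite index} subfactor of an amplification of the other or of its opposite. This condition exactly characterizes complementation in finite powers (Theorem \ref{index}). With the examples of Popa and Vaes \cite{PV}, we get a factor $\M$ such that $L_p(\N)\simeq L_p(\M)$ forces $\N\cong\M$ for every II$_1$ factor $\N$, and such that $L_p(\M)$ is not isomorphic to its square (Theorem \ref{super}).

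The starting point is that of \cite{PR,Ri}: plurisubharmonicity replaces convexity, and factorizations take the form of anticommutators. We expand the bilinear map $T(xy)$ at a point where it is largest, as Kaijser \cite{Kai} did for scalar forms. The first order term is an anticommutator, and the Mazur maps identify the second order term. The resulting formula is an analytic counterpart of the decomposition of low rank polynomial matrices in \cite{EGOW}. It produces $\pi$ and $\sigma$ on matrix subalgebras of $\M$. To reach all of $\M$ we use the little Grothendieck inequality, in a way borrowed from Christensen's work on derivations \cite{C}.

Throughout, $0<p<1$ is fixed. The constants $C_p$, $c_p$, $C_{p,\eta}$ depend only on their indices.

\section{Operators}
\subsection{Main result}

Set
$$\frac1r=\frac1p-1,\qquad s=1-\frac p2.$$
For $d\in L_p^+$ we have $d^{p/2}\in L_2$, $d^{1-p}\in L_r$ and $d^sL_2\subset L_p$. Norms and limits of products are taken in the space given by H\"older's inequality, unless otherwise stated.

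Let $(\M,\tau)$ be a II$_1$ factor and $\N$ a semifinite von Neumann algebra. We view $\N$ as the corner $\N\otimes e_{11}$ of $\tilde\N=\N\bar\otimes B(\ell_2)$. A \emph{row} is an element with $a=e_{11}a$ and a \emph{column} is one with $b=be_{11}$. To treat homomorphisms and antihomomorphisms together, put
$$\hat\N=\N\oplus\N^\op,\qquad \R=\hat\N\bar\otimes B(\ell_2)=\tilde\N\oplus\tilde\N^\op.$$
The map $\Sigma(w_1,w_2)=w_1+w_2$ is a contraction from $L_p(\hat\N)$ to $L_p(\N)$. Homomorphisms need not be unital.

\begin{thm}\label{main}
Let $T:L_p(\M)\to L_p(\N)$ be a bounded linear map. There are a normal $*$-homomorphism $\theta:\M\to\R$, an element $h\in L_r(\R)^+$ commuting with $\theta(\M)$, a row $a$ and a column $b$ in $L_2(\R)$, such that $\|h\|_r\leq C_p\|T\|$ and for all $x\in\M$
$$T(x)=\Sigma\big(a\,\theta(x)\,h\,b\big),\qquad \|a\theta(x)\|_2\leq\|x\|_2,\qquad\|\theta(x)b\|_2\leq\|x\|_2.$$
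Conversely, any such $\theta,h,a,b$ define an operator with $\|T\|\leq\|h\|_r$.
\end{thm}

Writing $\theta=(\pi,\sigma)$ gives the formula of the introduction. The converse is easy. The functional $\tau(h^r\theta(\cdot))$ is a normal trace on the factor $\M$, so $\|\theta(y)h\|_r\leq\|h\|_r\|y\|_r$. It remains to write $x=u|x|^{p/2}\cdot|x|^{1-p}\cdot|x|^{p/2}$ and use H\"older's inequality.

The direct part occupies the next three subsections. We use the following known facts.
\begin{itemize}
\item Raynaud's theorem \cite{Ray}. Given von Neumann algebras $\cL_n$ and a free ultrafilter $\mathfrak U$, there is a von Neumann algebra $\cL\supset\prod_{\mathfrak U}\cL_n$ with $\prod_{\mathfrak U}L_t(\cL_n)=L_t(\cL)$ for $0<t<\infty$. These identifications respect adjoints, positivity, products and powers. We call $\cL$ the ultraproduct. Moreover, the Mazur maps $u|x|\mapsto u|x|^t$ are continuous.
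\item If $d\in L_p^+$ has support $P$, then $d^sL_2$ is dense in $PL_p$, see \cite[Lemma 1.1]{JX}.
\item The function $\|\cdot\|_p^p$ is plurisubharmonic for semifinite algebras \cite{X}, hence also for their ultraproducts.
\item Stegall's principle \cite{St}. A bounded continuous real function on a closed ball of a Hilbert space attains its maximum after addition of a suitable, arbitrarily small, real linear functional.
\item The little Grothendieck inequality of Pisier and Haagerup \cite{H}. For a bounded linear map $S$ from a $C^*$-algebra to a Hilbert space,
\begin{equation}\label{GT}
\sum\|S(z_i)\|^2\leq\|S\|^2\Big(\Big\|\sum z_i^*z_i\Big\|+\Big\|\sum z_iz_i^*\Big\|\Big).
\end{equation}
\end{itemize}
The next lemma holds in any von Neumann algebra. We also use it after taking adjoints.

\begin{lemma}\label{weight}
Let $d\in L_p^+$, $t>0$, and let $(v_n)$ be bounded in $L_2$.

{\rm(a)} If $v_nd^t$ converges and $v$ is a weak cluster point of $(v_n)$, then $v_nd^{t'}\to vd^{t'}$ for all $t'>0$.

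{\rm(b)} If $\|d\|_p=1$, $\|v_n\|_2\leq1$ and $\|v_nd^t\|\to1$, there are contractions $w_n=w_n\supp(d)$ with $w_n^*v_n\to d^{p/2}$ and $v_n-w_nd^{p/2}\to0$. In particular $v_n^*v_n\to d^p$.
\end{lemma}

\begin{proof}
We may assume $\|d\|_p\leq1$. Then for $u\in L_2$, $\|ud^t\|$ is nonincreasing in $t$, and
\begin{equation}\label{half}
\|ud^t\|^2=\|ud^{2t}u^*\|\leq\|ud^{2t}\|\,\|u\|_2.
\end{equation}
For (a), let $w=\lim v_nd^t$. Take a subsequence converging weakly to $v$ along which $\|v_nd^t-w\|$ decreases geometrically. Some convex combinations $v_n'$ of its tails converge to $v$ in norm, and the geometric decay ensures that $v_n'd^t\to w$. So $w=vd^t$, and we conclude by \eqref{half} with $u=v_n-v$ and monotonicity.

For (b), \eqref{half} and monotonicity give $\|v_nd^{p/2}\|_1\to1$. The partial isometry $w_n$ in the polar decomposition of $v_nd^{p/2}$ satisfies $\tr(w_n^*v_nd^{p/2})\to1$. Both limits follow by expanding the squared $L_2$-norms.
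\end{proof}

\subsection{Expansion at a maximum}

Let $\E_z$ be the average over the unit circle. We say that an $L_p$-valued polynomial $F$ with $F(0)=d\geq0$ has \emph{excess} at most $K$ if
$$\forall t>0,\qquad \E_z\|F(tz)\|_p^p\leq\|d\|_p^p+\frac p2Kt^2.$$

\begin{lemma}\label{first}
In a semifinite algebra, if $F(z)=d+zX$ has excess at most $K$, then $X=d^s\xi+\xi d^s$ for some $\xi$ with $\|\xi\|_2^2\leq C_pK$.
\end{lemma}

\begin{proof}
For $\lambda>0$, put $\psi_\lambda(z)=\|(\lambda+F(z)F(z)^*)^{-1/2}X(\lambda+F(z)^*F(z))^{-1/2}\|_2^2$. If $d$ and $X$ are bounded with supports of finite trace, differentiation gives
$$\partial\bar\partial\,\tau\log(1+|F|^2/\lambda)=\lambda\psi_\lambda.$$
As $u^{p/2}=c_p\int_0^\infty\log(1+u/\lambda)\lambda^{p/2-1}\mathrm d\lambda$, Green's formula yields
$$\E_z\|F(tz)\|_p^p-\|d\|_p^p\geq c_pt^2\int_{|z|<1}\int_0^\infty\lambda^{p/2}\psi_\lambda(tz)\,\mathrm d\lambda\,\log\frac1{|z|}\,\mathrm dA(z).$$
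The $L_2$-norm is lower semicontinuous for convergence in measure. By Fatou's lemma the inequality extends to all $d\in L_p^+$ and $X\in L_p$, and letting $t\to0$ we get $\int\lambda^{p/2}\psi_\lambda(0)\,\mathrm d\lambda\leq C_pK$. In particular $Y=(1+d^2)^{-1/2}X(1+d^2)^{-1/2}$ lies in $L_2$. Now for $u,v\geq0$,
$$\int_0^\infty\frac{\lambda^{p/2}\,\mathrm d\lambda}{(\lambda+u^2)(\lambda+v^2)}\geq c_p\max(u,v)^{p-2}\geq\frac{c_p}{(u^s+v^s)^2},$$
all terms being infinite at $(0,0)$. Apply the joint functional calculus of the left and right multiplications $L_d,R_d$ to $\phi(u,v)=\sqrt{(1+u^2)(1+v^2)}/(u^s+v^s)$. Then $\xi=\phi(L_d,R_d)Y$ is well defined and has the required properties.
\end{proof}

\begin{lemma}\label{second}
In an ultraproduct of semifinite algebras, let $F(z)=d+zX+z^2Z$ have excess at most $K$, and let $P=\supp(d)$. There are unique $A\in P^\perp L_2P$ and $A'\in PL_2P^\perp$ with $P^\perp X=Ad^s$ and $XP^\perp=d^sA'$. They have norm at most $\sqrt K$, and
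$$P^\perp ZP^\perp=A\,d^{1-p}A'.$$
\end{lemma}

\begin{proof}
Uniqueness is clear. By the H\"older and arithmetic-geometric mean inequalities,
$$\|PF\|_p^p\leq\big\|P|F^*|^{p/2}\big\|_2^p\,\|F\|_p^{ps}\leq\|F\|_p^p-\frac p2\big\|P^\perp|F^*|^{p/2}\big\|_2^2.$$
By plurisubharmonicity, $\E_z\|PF(tz)\|_p^p\geq\|d\|_p^p$. Hence $A(z)=z^{-1}P^\perp|F(z)^*|^{p/2}$ satisfies $\E_z\|A(tz)\|_2^2\leq K$, and so does $A'(z)=z^{-1}|F(z)|^{p/2}P^\perp$. With $F=U|F|$, we have
$$z^{-1}P^\perp F=A(z)\,U|F|^s,\qquad z^{-2}P^\perp FP^\perp=A(z)\,U|F|^{1-p}A'(z).$$
By continuity of the Mazur maps, $U|F|^t\to d^t$ as $z\to0$.

Along any sequence $z_n\to0$ with $A(z_n)$ bounded, we get $A(z_n)d^s\to P^\perp X$. By Lemma \ref{weight}(a), $A$ exists, $\|A\|_2\leq\liminf\|A(z_n)\|_2$, and $A(z_n)d^{(1-p)/2}\to Ad^{(1-p)/2}$. A suitable choice of $(z_n)$ gives $\|A\|_2^2\leq K$. The same holds for $A'$. In particular $P^\perp XP^\perp=0$, so $z^{-2}P^\perp FP^\perp=P^\perp ZP^\perp$. It remains to take the limit along a sequence where both $A(z_n)$ and $A'(z_n)$ are bounded.
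\end{proof}

We apply these lemmas to bilinear maps on Hilbert spaces $H_1,H_2$. From now on, $\alpha$ denotes a linear map from $H_1$ to the rows of $L_2(\R)$, and $\beta$ a linear map from $H_2$ to its columns.

\begin{prop}\label{approx}
Let $B:H_1\times H_2\to L_p(\N)$ be bilinear with $\|B\|\leq1$. There are $\alpha$, $\beta$ and $h\in L_r(\R)^+$, of norms at most $C_p$, such that $E(x,y)=B(x,y)-\Sigma(\alpha(x)h\beta(y))$ satisfies, for all $\eta>0$ and all finite families,
$$\Big\|\sum_iE(x_i,y_i)\Big\|_p^p\leq C_{p,\eta}\Big(\sum_i\|x_i\|\|y_i\|\Big)^p+\eta\sum_i\big(\|x_i\|\|y_i\|\big)^p.$$
\end{prop}

\begin{proof}
Outside a ball of radius $C_p$ in $H_1\oplus H_2$, the function $\|B(x,y)\|_p^p-\frac p2(\|x\|^2+\|y\|^2)$ is less than $-\|(x,y)\|$. By Stegall's principle, some perturbation by a real linear functional of norm at most 1 has a global maximum $(x_0,y_0)$ in this ball. Write $B(x_0,y_0)=Wd$ with $d\geq0$ and $W$ unitary in $\tilde\N$, and let $B'=W^*B$. Then $\|d\|_p\leq C_p$. The linear perturbation disappears on averaging over circles, so $B'(x_0+zx,y_0+zy)$ has excess at most $\|x\|^2+\|y\|^2$.

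Taking the solutions of least norm in Lemma \ref{first}, we get linear maps $\xi,\zeta$ into $L_2(\tilde\N)$, of norm at most $C_p$, with
$$B'(x,y_0)=d^s\xi(x)+\xi(x)d^s,\qquad B'(x_0,y)=d^s\zeta(y)+\zeta(y)d^s.$$
Put $E'(x,y)=B'(x,y)-\xi(x)d^{1-p}\zeta(y)-\zeta(y)d^{1-p}\xi(x)$. We claim that for unit vectors $x,y$, there are $v,w$ of $L_2$-norm at most $C_{p,\eta}$ with
$$\|E'(x,y)-d^sv-wd^s\|_p^p\leq\eta.$$
Otherwise, fix a bad $\eta$, choose a counterexample for each bound $n$, and take the ultraproduct. We obtain elements $d,\xi,\zeta,E'$, and $Z$ coming from $B'(x,y)$. For both signs, the polynomial
$$d+z\big(d^s(\xi\pm\zeta)+(\xi\pm\zeta)d^s\big)\pm z^2Z$$
has excess at most 2. Lemma \ref{second} gives $\pm P^\perp ZP^\perp=P^\perp(\xi\pm\zeta)d^{1-p}(\xi\pm\zeta)P^\perp$. Subtracting, $P^\perp E'P^\perp=0$. Thus $E'$ lies in $PL_p+L_pP$, where $d^sL_2+L_2d^s$ is dense. Lifting an approximation contradicts the choice of the counterexamples.

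The claim and the $p$-triangle inequality give the stated estimate for $E'$. Finally, take $h=(d^{1-p},d^{1-p})$, $\alpha(x)=(e_{11}W\xi(x),\xi(x)e_{11})$ and $\beta(y)=(\zeta(y)e_{11},e_{11}W\zeta(y))$, so that $E=e_{11}WE'e_{11}$.
\end{proof}

For finite families $\bx=(x_i)$ and $\by=(y_j)$, we write
$$B(\bx,\by)=\sum B(x_i,y_j)\otimes e_{ij},\quad\alpha(\bx)=\sum e_{i1}\alpha(x_i),\quad\beta(\by)=\sum\beta(y_j)e_{1j}.$$
Let $\kappa(B)$ be the supremum of $\|B(\bx,\by)\|_p$ over families with $\sum\|x_i\|^2\leq1$ and $\sum\|y_j\|^2\leq1$. A sequence of such pairs approaching the supremum is called \emph{maximizing}.

\begin{prop}\label{optimal}
Let $B:H_1\times H_2\to L_p(\hat\N)$ be bilinear with $\kappa(B)=1$. There are $d\in L_p(\R)^+$ of norm 1, with support $P$, and contractions $\alpha=\alpha P$, $\beta=P\beta$, such that $B(x,y)=\alpha(x)d^{1-p}\beta(y)$. For every maximizing sequence,
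\begin{equation}\label{max}
\alpha(\bx^n)^*\alpha(\bx^n)\to d^p,\qquad\beta(\by^n)\beta(\by^n)^*\to d^p.
\end{equation}
\end{prop}

\begin{proof}
For any such factorization, in any algebra, \eqref{max} follows from Lemma \ref{weight}(b).

We first find one in an ultrapower $\cL$ of $\R$, where the constant sequences form a closed copy of $L_t(\R)$. Fix a maximizing sequence and consider the polynomials
$$F_n(z)=W_n^*B\big((zx,\bx^n),(zy,\by^n)\big).$$
Here $W_n$ is a unitary, independent of $x,y$, with $W_ne_{11}=e_{11}$ and $F_n(0)\geq0$. We have
$$\|F_n(z)\|_p^p\leq(1+|z|^2\|x\|^2)^{p/2}(1+|z|^2\|y\|^2)^{p/2},$$
so $(F_n(z))_n=d+zX+z^2Z$ has excess at most $\|x\|^2+\|y\|^2$. Moreover $e_{11}d=0$, $Z=B(x,y)$, $e_{11}X$ is a linear function of $x$ alone and $Xe_{11}$ is a linear function of $y$ alone. Lemma \ref{second} gives the factorization with $\alpha(x)=e_{11}A$ and $\beta(y)=A'e_{11}$. Taking $y=0$ or $x=0$ shows that these are contractions.

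To come back to $\R$, put $\gamma(y)=d^s\beta(y)$. By \eqref{max},
\begin{equation}\label{gamma}
\gamma(y)^*\gamma(y')=\lim B(\bx^n,y)^*B(\bx^n,y'),\qquad d^2=\lim\gamma(\by^n)\gamma(\by^n)^*.
\end{equation}
So $\gamma(y)^*\gamma(y')$ is constant. Let $(y_j)$ list nonzero multiples of all the entries of the $\by^n$, with $\sum\|y_j\|^p<\infty$. Then $G=\sum\gamma(y_j)e_{1j}$ has left support $P$, and $|G|$ is constant. Write $G=U|G|$ and replace $\alpha,d,\beta$ by $\alpha U$, $U^*dU$, $U^*\beta$. Now the $\gamma(\by^n)$ are constant. Hence so are $d$ and
$$d^{2+s}\beta(y)=\lim\gamma(\by^n)\gamma(\by^n)^*\gamma(y),\qquad\alpha(x)d^{1+s}=\lim B(x,\by^n)\gamma(\by^n)^*.$$

For $v=(v_n)\in L_2(\cL)$, let $\bar v\in L_2(\R)$ be the weak limit of $(v_n)$ along the ultrafilter. If $vd^t$ is constant, Lemma \ref{weight}(a) applied to a subsequence gives $vd^t=\bar vd^t$, that is $(v-\bar v)P=0$. So we may replace $\alpha(x)$ and $\beta(y)$ by their weak limits without changing the product. Finally we cut them by the support of $d$ in $\R$.
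\end{proof}

\subsection{Matrix subalgebras}

Fix increasing unital subalgebras $\A_n\cong M_{2^n}$ of $\M$, with union $\A$. Let $m_{ij}$ be matrix units of $\A_n$. Let $G_n$ and $U_n$ be the unitary groups of $\A_n$ and of $\A_n'\cap\M$, and let $\E_g$ be the Haar average over $G_n$. We only average functions with finite dimensional range.

Let $\pi$ be a $*$-homomorphism and $\sigma$ a $*$-antihomomorphism from $\A$ to a von Neumann algebra. For $v\in L_2$,
\begin{equation}\label{cross}
\|\E_g\,\pi(g)^*v\sigma(g)\|_2\leq2^{-n}\|v\|_2,\qquad\|\E_g\,\sigma(g)v\pi(g)^*\|_2\leq2^{-n}\|v\|_2.
\end{equation}
Indeed, the first average is $2^{-n}\sum\pi(m_{ji})v\sigma(m_{ij})$. The terms lie in the mutually orthogonal spaces $\pi(m_{jj})L_2\sigma(m_{ii})$ and have norms $\|\pi(m_{ii})v\sigma(m_{jj})\|_2$. The second estimate follows by taking adjoints.

\begin{lemma}\label{unique}
Let $a_i,b_i\in L_2$, and let $h_1,h_2\in L_r^+$ commute with $\pi(\A)$ and $\sigma(\A)$ respectively. If $a_1\pi(x)h_1b_1+b_2h_2\sigma(x)a_2=0$ for all $x\in\A$, then both terms vanish at $x=1$.
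\end{lemma}

\begin{proof}
We may assume $\pi(1)=\supp(h_1)$ and $a_1=a_1\pi(1)$. Take a contraction $w$ with $wa_1=|a_1|$. By \eqref{cross},
$$\E_g\big[\pi(g)^*|a_1|\pi(g)\big]h_1b_1=-\E_g\big[\pi(g)^*wb_2\sigma(g)\big]h_2a_2\to0.$$
The maps $v\mapsto\E_g\,\pi(g)^*v\pi(g)$ are decreasing orthogonal projections on $L_2$. So the left bracket converges to some $c\geq0$ commuting with $\pi(\A)$, and $\supp(c)h_1b_1=0$.

Let $e=\pi(1)-\supp(c)$. The positive vector $\zeta=eh_1^{r/2}e$ has support $e$ and is fixed by all these projections. Thus $\tr(|a_1|\zeta)=\tr(c\zeta)=0$, so $a_1e=0$ and $a_1h_1b_1=0$.
\end{proof}

\begin{prop}\label{split}
Let $T:L_p(\M)\to L_p(\N)$ be bounded. There is a bilinear map $B:L_2(\M)\times L_2(\M)\to L_p(\hat\N)$ with $\kappa(B)\leq C_p\|T\|$ such that

{\rm(i)} $\Sigma B(x,y)=T(xy)$,

{\rm(ii)} $B(xg,y)=B(x,gy)$ for $g\in\A$,

{\rm(iii)} $\ep_n=\sup\{\|B(xz^*,zy)-B(x,y)\|_p\;;\;z\in U_n,\ \|x\|_2,\|y\|_2\leq1\}$ tends to $0$.
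\end{prop}

\begin{proof}
Call a bilinear map \emph{$n$-factorable} with constant $C$ if it equals $\alpha(x)h\beta(y)$, where $\alpha$, $\beta$ and $h\in L_r(\R)^+$ have norms at most $C$, and there is a $*$-homomorphism $\theta:\A_n\to\R$ commuting with $h$ such that $\alpha(xg)=\alpha(x)\theta(g)$ and $\beta(gy)=\theta(g)\beta(y)$. By direct sums, differences of such maps are again $n$-factorable. For sequences of $n$-factorable maps $B_n,B_n'$ with bounded constants,
\begin{equation}\label{stable}
\|\Sigma B_n-\Sigma B_n'\|\to0\quad\Longrightarrow\quad\|B_n-B_n'\|\to0.
\end{equation}
To see this, take any unit vectors $x_n,y_n$ and apply Lemma \ref{unique} in an ultrapower of $\tilde\N$ to the map $g\mapsto((B_n-B_n')(x_ng,y_n))_n$ on $\A$.

Assume $\|T\|=1$ and put $k=2^n$. By H\"older's inequality, $(x,y)\mapsto T(xy)$ has norm at most $k^{-1/r}$ on $L_2(\M)m_{11}\times m_{11}L_2(\M)$. Proposition \ref{approx} gives $\alpha_0,\beta_0$ of norm at most $C_p$, and $h_0$ with $\|h_0\|_r\leq C_pk^{-1/r}$. Set
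$$B_n(x,y)=\sum_{i=1}^k\alpha_0(xm_{i1})\,h_0\,\beta_0(m_{1i}y).$$
This map is $n$-factorable with constant $C_p$, using $h=1\otimes h_0$ and $\theta(g)=g\otimes1$ in $M_k\otimes\R\cong\R$. For unit vectors $x,y$, the numbers $t_i=\|xm_{i1}\|_2\|m_{1i}y\|_2$ satisfy $\sum t_i\leq1$ and $\sum t_i^p\leq k^{1-p}$. As $p/r=1-p$, we obtain for every $\eta>0$
$$\|T(xy)-\Sigma B_n(x,y)\|_p^p\leq C_{p,\eta}k^{p-1}+\eta.$$
So $\Sigma B_n(x,y)\to T(xy)$ uniformly on the unit balls.

Since $B_{n'}$ is $n$-factorable for $n'\geq n$, \eqref{stable} shows that $(B_n)$ is Cauchy. Its limit $B$ satisfies (i), (ii) and $\kappa(B)\leq C_p$. For $z_n\in U_n$, the map $B_n(xz_n^*,z_ny)$ is also $n$-factorable, so \eqref{stable} gives (iii).
\end{proof}

\subsection{Extension to the whole factor}

We may assume $T\neq0$ and rescale so that $\kappa(B)=1$. Take $\alpha,\beta,d,P$ from Proposition \ref{optimal} and a maximizing sequence $(\bx^n,\by^n)$. Put
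$$h=d^{1-p},\qquad\Omega=d^{p/2},\qquad\Q=P\R P,$$
so that $h\Omega=d^s$. By \eqref{max}, the right supports of the $\alpha(x)$ have supremum $P$. So do the left supports of the $d^t\beta(y)$, for each $t\geq0$.

Let $g\in\A$ be unitary. By (ii), $(\bx^ng,g^*\by^n)$ and $(\bx^ng^*,g\by^n)$ are maximizing. The first formula in \eqref{gamma} gives $\gamma(gy)^*\gamma(gy')=\gamma(y)^*\gamma(y')$. Hence there is a unique unitary $\theta(g)\in\Q$ with $\gamma(gy)=\theta(g)\gamma(y)$ for all $y$. The second formula shows that it commutes with $d$. Using (ii) again,
$$\beta(gy)=\theta(g)\beta(y),\qquad\alpha(xg)=\alpha(x)\theta(g).$$
These relations determine $\theta(g)$, so $\theta$ extends to a unital $*$-homomorphism $\theta=(\pi,\sigma):\A\to\Q$. We have to extend it to $\M$, starting from the asymptotic invariance (iii).

\begin{lemma}\label{weak}
Let $z_n\in U_n$. There are contractions $t_n\in\Q$ commuting with $\theta(\A_n)$ such that $t_n\beta(z_ny)\to\beta(y)$ weakly for every $y\in L_2(\M)$.
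\end{lemma}

\begin{proof}
Repeating terms, we may assume that the lengths $l_n$ of $\bx^n,\by^n$ satisfy $l_n^{2/p}\ep_n\to0$. Then
\begin{equation}\label{close}
B(\bx^nz_n^*,z_n\by^n)-B(\bx^n,\by^n)\to0,
\end{equation}
so $(\bx^nz_n^*,z_n\by^n)$ is maximizing. Let $w_n$ and $w_n'$ be given by Lemma \ref{weight}(b) for $\alpha(\bx^n)$ and $\alpha(\bx^nz_n^*)$, and put $c_n=w_n^*w_n'\in\Q$. Both $w_n^*w_n\Omega$ and $w_n'^*w_n'\Omega$ tend to $\Omega$.

Multiplying each matrix in \eqref{close} by its adjoint and using \eqref{max}, we get $w_nd^2w_n^*-w_n'd^2w_n'^*\to0$. Hence $d^2c_n-c_nd^2\to0$. In any ultrapower $(c_n)$ commutes with $d^2$, thus with $d^s$, and so $d^sc_n-c_nd^s\to0$.

Next, $B(\bx^nz_n^*,z_ny)-B(\bx^n,y)\to0$ uniformly for $\|y\|_2\leq1$. Multiplying by $w_n^*$ gives
$$d^s\big(c_n\beta(z_ny)-\beta(y)\big)\to0,$$
again uniformly. Apply this to $g_ny$, where $g_n\in G_n$ is arbitrary and commutes with $z_n$. By Lemma \ref{weight}(a), $\theta(g_n)^*c_n\theta(g_n)\beta(z_ny)\to\beta(y)$ weakly. As this holds for every choice of $(g_n)$, we can take $t_n=\E_g\,\theta(g)^*c_n\theta(g)$.
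\end{proof}

The weak convergence improves to a norm estimate when the unitaries of $U_n$ cannot much increase $\|\beta(\by)\|_2$. That estimate then passes to all unitaries of $\M$.

\begin{lemma}\label{tight}
Let $\by$ be a finite family and $\eta>0$. Assume that for some $n_0$,
$$\forall z\in U_{n_0},\qquad\|\beta(z\by)\|_2^2\leq\|\beta(\by)\|_2^2+\eta^2.$$
Then there is $c\in\R$ such that, for $n$ large and every unitary $u\in\M$, some $\xi\in L_2(\Q)$ satisfies
$$\|\xi\|_2\leq4,\qquad\E_g\|\beta(ug\by)-\xi\theta(g)c\|_2^2\leq16\eta^2.$$
\end{lemma}

\begin{proof}
Choose $c\in\R$ with $\|\beta(\by)-\Omega c\|_2\leq\eta$. The formula
$$\nu_n(u)^2=\inf_{\xi\in L_2(\Q)}\Big(\E_g\|\beta(ug\by)-\xi\theta(g)c\|_2^2+\eta^2\|\xi\|_2^2\Big)$$
defines a Hilbertian seminorm on $\M$, invariant under left and right multiplication by $G_n$.

Let $z_n\in U_n$, with $t_n$ as in Lemma \ref{weak}. Expanding the square gives $\|\beta(z_n\by)-t_n^*\beta(\by)\|_2^2\leq\eta^2+o(1)$. For $\xi=t_n^*\Omega$, we have
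$$\beta(z_ng\by)-\xi\theta(g)c=\theta(g)\big(\beta(z_n\by)-t_n^*\Omega c\big).$$
Hence $\sup_{U_n}\nu_n^2\leq5\eta^2+o(1)$. By the Russo--Dye theorem, the same bound holds on the unit ball of $\A_n'\cap\M$.

Write a unitary of $\M$ as $u=\sum m_{ij}u_{ij}$ with $u_{ij}\in\A_n'\cap\M$. The group $G_n\times G_n$ acts irreducibly on $\A_n$, so Schur's lemma gives $\nu_n(u)^2=2^{-n}\sum\nu_n(u_{ij})^2$. Since $\sum u_{ij}^*u_{ij}=\sum u_{ij}u_{ij}^*=2^n$, \eqref{GT} yields $\nu_n(u)^2\leq10\eta^2+o(1)$, uniformly in $u$.
\end{proof}

\begin{lemma}\label{key}
For every unitary $u\in\M$ there is $\Theta$ in the unit ball of $L_2(\Q)$ with $\alpha(xu)d^s=\alpha(x)h\Theta$ for all $x\in L_2(\M)$.
\end{lemma}

\begin{proof}
Fix $\ep>0$ and a finite subset $\mathcal F$ of the unit ball of $L_2(\M)$. We first solve the equation approximately on $\mathcal F$. The order of the choices matters.

By Lemma \ref{weight}(b), there is $0<\delta\leq\ep^2/2$ with the following property. If $\bx,\by$ have norm at most 1 and $\|B(\bx,\by)\|_p>1-\delta$, then $\|\beta(\by)v-\Omega\|_2\leq\ep$ for some contraction $v\in\R$. Fix such a pair $(\bx,\by^0)$, of length $l$. Note that $\|\beta(\by^0)\|_2>1-\delta$.

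Next choose a projection $f\in\N$, viewed as $(f,f)\otimes1\in\R$, and $\Lambda>0$, such that
$$\|\beta(\by^0)f\|_2>1-\delta,\qquad\|f\alpha(x)h\|_\infty\leq\Lambda\quad(x\in\mathcal F).$$
This is possible because the second condition can be met with $\tau(1-f)$ arbitrarily small.

By (iii) and Lemma \ref{weak}, there is $n_0$ such that for all $z\in U_{n_0}$,
$$\|B(\bx z^*,z\by^0)\|_p>1-\delta,\qquad\|\beta(z\by^0)f\|_2>1-\delta.$$
Put $\eta=\ep/(\Lambda\sqrt l)$. Choose $z\in U_{n_0}$ for which $\|\beta(z\by^0)\|_2^2$ is within $\eta^2$ of its supremum, and set $\by=z\by^0$. As $U_{n_0}$ is a group, Lemma \ref{tight} applies to $\by$. Moreover $\|\beta(\by)(1-f)\|_2\leq\ep$, so there is a contraction $v$ with $\|\beta(\by)fv-\Omega\|_2\leq2\ep$.

For $n$ large, let
$$\Theta=\E_g\,\beta(ug\by)fv\theta(g)^*,\qquad\Omega'=\E_g\,\theta(g)\beta(\by)fv\theta(g)^*.$$
Then $\Theta$ lies in the unit ball of $L_2(\Q)$ and $\|\Omega'-\Omega\|_2\leq2\ep$. For $x\in\mathcal F$, put $W_j(g)=B(xu,gy_j)-B(x,ugy_j)$. We have
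$$I:=\alpha(xu)h\Omega'-\alpha(x)h\Theta=\sum_{j=1}^l\E_g\,W_j(g)\,f\,e_{1j}v\,\theta(g)^*.$$
By (i), the two components of $W_j(g)$ are opposite. So the first component of $I$ is
$$I_1=-\sum_j\E_g\,W_j(g)_2\,f\,v_j\,\pi(g)^*,$$
where the $v_j$ are contractions and the products are now taken in $\tilde\N$.

By Lemma \ref{tight}, $\beta(ugy_j)=\xi\theta(g)c_j+\rho_j(g)$, with $c_j=ce_{j1}$ and $\sum_j\E_g\|\rho_j(g)\|_2^2\leq16\eta^2$. Second components multiply in reverse order, so
$$W_j(g)_2=\beta(y_j)_2h_2\sigma(g)\alpha(xu)_2-(c_j)_2\sigma(g)\xi_2h_2\alpha(x)_2-\rho_j(g)_2h_2\alpha(x)_2.$$
Recall that $\|h_2\alpha(x)_2f\|_\infty\leq\Lambda$. By \eqref{cross}, the contribution of the first term to $I_1$ has $L_p$-norm at most $l^{1/p}2^{-n}$, and that of the second has $L_2$-norm at most $4l\Lambda\|c\|2^{-n}$. The contribution of the third has $L_2$-norm at most $4\eta\Lambda\sqrt l=4\ep$. Exchanging $\N$ and $\N^\op$ gives the same bounds for $I_2$.

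Taking $n$ large enough for each $(\mathcal F,\ep)$, we obtain a net $(\Theta_i)$ in the unit ball of $L_2(\Q)$ with $\alpha(x)h\Theta_i\to\alpha(xu)d^s$ in measure for every $x$. Let $\Theta$ be a weak cluster point. If $e$ is a projection with $e\alpha(x)h$ bounded, the net $e\alpha(x)h\Theta_i$ is bounded in $L_2$ and converges in measure, hence weakly. So $e\alpha(x)h\Theta=e\alpha(xu)d^s$, and we let $e$ increase to 1.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{main}]
Let $u$ and $\Theta$ be as in Lemma \ref{key}. Then
$$\alpha(\bx^n)d^s=\alpha(\bx^nu^*)h\Theta,$$
and the norm of the left side tends to 1 by \eqref{max}. Hence $\|\alpha(\bx^nu^*)h\|\to1$ and $\|h\Theta\|=1$. By Lemma \ref{weight}(b), $|\alpha(\bx^nu^*)|^2\to d^p$ and $\Theta\Theta^*=d^p$. Thus $\Theta=\Omega w$ with $w\in\Q$ and $ww^*=P$. Taking squared moduli in the display and passing to the limit gives $d^2=w^*d^2w$. So $w$ is a unitary of $\Q$ commuting with $d$, and Lemma \ref{key} now reads $\alpha(xu)=\alpha(x)w$.

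This relation determines $w$. Therefore $\theta$ extends to a unital $*$-homomorphism $\M\to\Q$ commuting with $h$, such that $\alpha(xu)=\alpha(x)\theta(u)$ for all $u\in\M$. It is normal because $\|\alpha(x)\theta(u)\|_2\leq\|xu\|_2$. For $g\in\A$, we have
$$\Sigma\Big(\alpha(x)\theta(g)h\big(\theta(u)\beta(y)-\beta(uy)\big)\Big)=T(xguy)-T(xguy)=0.$$
By Lemma \ref{unique}, $\alpha(x)h(\theta(u)\beta(y)-\beta(uy))=0$ for all $x$, so $\beta(uy)=\theta(u)\beta(y)$. We take $a=\alpha(1)$ and $b=\beta(1)$. Undoing the normalization gives $\|h\|_r=\kappa(B)\leq C_p\|T\|$.
\end{proof}

\begin{rk}{\rm
The projections $1_{[\lambda,\infty)}(h)$, $\lambda>0$, have finite trace and commute with $\theta(\M)$. So $\theta$ is a direct sum of homomorphisms into corners of finite trace. For instance, $T=0$ whenever $\N$ is of type I.
}\end{rk}

\subsection{Applications to the isomorphism problem}

Two II$_1$ factors are \emph{virtually isomorphic} if one is isomorphic to a finite index subfactor of an amplification of the other. This is an equivalence relation.

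\begin{thm}\label{index}
For II$_1$ factors $\M$ and $\N$, the following are equivalent:

{\rm(a)} $L_p(\M)$ is isomorphic to a complemented subspace of $L_p(\N)^k$ for some $k\geq1$,

{\rm(b)} $\M$ is virtually isomorphic to $\N$ or to $\N^\op$.

\noindent In particular, {\rm(b)} holds as soon as $L_p(\M)\simeq L_p(\N)$.
\end{thm}

\begin{proof}
Let $\M\subset\N^t$ have finite index $j$, with conditional expectation $\mathcal E$ and Jones projection $e$. The relation $exe=\mathcal E(x)e$ gives $\|\mathcal E(x)\|_p^p\leq j\|x\|_p^p$. So $L_p(\M)$ is complemented in $L_p(\N^t)$, which is a corner of some $L_p(M_k(\N))\simeq L_p(\N)^{k^2}$. As $L_p(\N^\op)=L_p(\N)$, (b) implies (a).

Assume (a). Replacing $\N$ by $M_k(\N)$, we have operators $T:L_p(\M)\to L_p(\N)$ and $S:L_p(\N)\to L_p(\M)$ with $ST=\mathrm{Id}$. Call an operator \emph{even} if it has the form of Theorem \ref{main} with $\sigma=0$, and \emph{odd} if it has that form with $\pi=0$. Each class is a vector space, and passing to the opposite algebra on either side exchanges them. By Lemma \ref{unique}, their intersection is zero. Write $T=T_1+T_2$ and $S=S_1+S_2$ accordingly, with
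$$T_1(x)=a\pi(x)hb,\qquad S_1(y)=a'\rho(y)h'b',$$
where $\pi(1)=\supp(h)$ and $\rho(1)=\supp(h')$.

Let $\tilde\rho=\rho\otimes\mathrm{Id}$ on $\tilde\N$. The maps $\alpha'(y)=(a'\otimes1)\tilde\rho(y)$ and $\beta'(y)=\tilde\rho(y)(b'\otimes1)$ are bounded on $L_2$, and $\iota(y)=\tilde\rho(y)(h'\otimes1)$ is positive and bounded on $L_r$. By density, $S_1(y_1y_2y_3)=\alpha'(y_1)\iota(y_2)\beta'(y_3)$ for a row $y_1\in L_2$, $y_2\in L_r$ and a column $y_3\in L_2$. Thus
$$S_1T_1(x)=\alpha'(a)\,\tilde\rho(\pi(x))\,\iota(h)\,\beta'(b)$$
is even. Using opposite algebras, $S_2T_2$ is even and the mixed products are odd. Therefore $\mathrm{Id}=S_1T_1+S_2T_2$, which we write as
$$x=\sum_{i=1,2}A_i\Pi_i(x)Y_i,$$
with rows $A_i=A_i\Pi_i(1)$ in $L_2$ and $\Pi_1=\tilde\rho\circ\pi$.

For every unitary $u\in\M$, $1=\sum u^*A_i\Pi_i(u)Y_i$. So the closed convex hull of the pairs $(u^*A_i\Pi_i(u))_{i=1,2}$ in $L_2\oplus L_2$ does not contain $0$. Its element of least norm is invariant. Replacing $\N$ by $\N^\op$ if necessary, we get a nonzero row $A\in L_2$ with $xA=A\,\tilde\rho(\pi(x))$ for all $x\in\M$.

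Let $f=1_{[\lambda,\infty)}(h)$ and $f'=1_{[\lambda,\infty)}(h')$, with $\lambda>0$ small. Then $\cP=f\tilde\N f$ is an amplification of $\N$, which contains $\M$ through $x\mapsto\pi(x)f$. The normal homomorphism $\psi(y)=\tilde\rho(y)(f'\otimes1)$ of $\cP$ has a unit $\psi(1)$ of finite trace $\tau(f)\tau(f')$. So the columns in $\psi(1)L_2$ form a $\cP$-$\M$-bimodule of finite right dimension. For $\lambda$ small enough, it contains the nonzero $\M$-central vector $\xi=\psi(1)A^*$.

Write $\langle y\xi,\xi\rangle=\tau(cy)$ for $y\in\cP$. Then $c\in L_1(\cP)^+$ commutes with $\M$. With $e=\supp(c)$, the map $y\xi\mapsto yc^{1/2}$ identifies the right $\M$-modules $\overline{\cP\xi}$ and $L_2(\cP)e$. Hence $L_2(e\cP e)$ has finite dimension over $\M$, that is, $\M e\subset e\cP e$ has finite index.
\end{proof}

The following examples cannot be distinguished by comparing subspaces.

\begin{cor}
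There is a continuum of II$_1$ factors with separable preduals whose $L_p$-spaces embed isometrically into each other and are pairwise nonisomorphic.
\end{cor}

\begin{proof}
The factors $Q_a$, $0<a\leq\frac12$, of \cite[Corollary B]{PV} embed unitally into each other and are pairwise not virtually isomorphic. They are Bernoulli crossed products whose base, a sum of two hyperfinite II$_1$ factors, has a trace preserving antiautomorphism. So $Q_a\cong Q_a^\op$, and Theorem \ref{index} applies.
\end{proof}

\begin{rk}{\rm
Finite index does produce isomorphisms. If a group $\Gamma$ of order 4 acts outerly on $\M$, the Fourier coefficients are bounded on $L_p$ by the first part of the proof of Theorem \ref{index}. Thus $L_p(\M\rtimes\Gamma)\simeq L_p(\M)^4\simeq L_p(M_2(\M))$.
}\end{rk}

When $\M$ has no nontrivial embedding into its amplifications, no ambiguity remains.

\begin{thm}\label{super}
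There is a II$_1$ factor $\M$ with separable predual such that, for every $0<p<1$ and every II$_1$ factor $\N$,
$$L_p(\N)\simeq L_p(\M)\quad\Longleftrightarrow\quad\N\cong\M.$$
Moreover, the spaces $L_p(\M)^j$, $j\geq1$, are pairwise nonisomorphic.
\end{thm}

\begin{proof}
By \cite[Theorem D]{PV}, there is a group measure space factor $\M$ for which every unital embedding $\M\to\M^t$ has $t\in\mathbb N$ and is unitarily conjugate to $x\mapsto1\otimes x$. Equivalently, every $\M$-bimodule of finite right dimension is a multiple of $L_2(\M)$. As a group measure space factor, $\M$ has an involutive $*$-antiautomorphism $x\mapsto x^\circ$. Both properties pass to $\cP=M_k(\M)$. We construct a trace on the algebra of all operators on $L_p(\cP)$.

Consider an even operator on $L_p(\cP)$. On each spectral projection of $h$ of finite trace, $\pi$ is a finite multiple of the identity representation, and $h$ is a scalar matrix. So the operator has the form
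$$x\mapsto\sum_i\lambda_ia_ixb_i,\qquad(\lambda_i)\in\ell_r,\quad\sum a_i^*a_i\leq1,\quad\sum b_ib_i^*\leq1,$$
with $a_i,b_i\in\cP$. By the Cauchy--Schwarz inequality, the sum over $i>m$ has norm at most $\sup_{i>m}|\lambda_i|$ on $L_1(\cP)$. Odd operators are obtained by composing with $x\mapsto x^\circ$. Hence every operator on $L_p(\cP)$ restricts to an operator on $L_1(\cP)$, which lies in the norm closed span of the maps $x\mapsto axb$ and $x\mapsto ax^\circ b$.

By \cite{Po}, we can choose the algebras $\A_n\subset\cP$ so that $\A'\cap\cP=\mathbb C$. Put
$$\Tr(T)=\lim_n\E_g\,\tau(g^*T(g)).$$
The limit is $\tau(a)\tau(b)$ for $x\mapsto axb$, and it is $0$ for $x\mapsto ax^\circ b$ by \eqref{cross}. The averages are bounded by the norm of $T$ on $L_1$, so the limit always exists. The identity $\Tr(ST)=\Tr(TS)$ is immediate on these generators, using $\tau(x^\circ)=\tau(x)$, and it extends by continuity.

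Two bounded projections with isomorphic ranges can be written $ST$ and $TS$, so they have the same trace. For projections $e,f\in\cP$, the map $x\mapsto exf$ has trace $\tau(e)\tau(f)$. For $k$ large, $L_p(\M^t)$ and $L_p(\M)^j$ are isomorphic to ranges of such maps, with traces $t^2/k^2$ and $j/k^2$. This proves the last assertion, and shows that $L_p(\M^t)\simeq L_p(\M)$ only if $t=1$.

Finally, let $L_p(\N)\simeq L_p(\M)$. Since $\M\cong\M^\op$, Theorem \ref{index} gives a finite index inclusion $\M\subset\N^{t'}$. The $\M$-bimodule $L_2(\N^{t'})$ is a multiple of $L_2(\M)$, so it is generated by its central vectors. Thus $\N^{t'}$ is generated by $\M$ and its finite dimensional relative commutant, which must be a full matrix algebra. So $\N\cong\M^t$ for some $t$, and $t=1$ by the previous paragraph.
\end{proof}

\end{document}
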